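\documentclass[reqno]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bz}{\mathbf z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
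\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{section}

\title{Zilber--Pink for tori in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of the Zilber--Pink conjecture for subvarieties of $\Gm^n$ of any dimension, in every characteristic $p>0$. The Frobenius makes the usual finiteness statement false, and we show that it accounts for all the additional subtori: the multiplicative relations on an optimal subvariety are spanned by vectors whose entries are signed sums of boundedly many powers of $p$.

The same holds for intersections with arbitrary cosets, uniformly in the degree. This gives a characteristic $p$ counterpart of the structure theorem of Zilber, Poizat and Bombieri--Masser--Zannier. Both results follow from an Ax--Schanuel inequality for the difference transcendence degree with respect to all nonstandard powers of the Frobenius.
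\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\medskip
\noindent\textbf{Unlikely intersections.}\quad
A subvariety $V\subset\Gm^n$ and a coset $T$ of a subtorus are expected to meet in dimension $\dim V+\dim T-n$. A component of larger dimension is called \emph{atypical}. In characteristic zero, the conjecture on intersections with tori (CIT) of Zilber \cite{zilber}, Pink \cite{pink} and Bombieri--Masser--Zannier \cite{bmz} predicts that finitely many torsion cosets account for all the atypical intersections of $V$ with torsion cosets. Its geometric part, known as weak CIT or as the structure theorem, allows arbitrary cosets. It says that the atypical components lie in translates of finitely many proper subtori \cite{zilber,poizat,bmz}. This is a consequence of Ax's theorem \cite{ax}, and it is a basic tool both in diophantine geometry and in model theory.

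\medskip
\noindent\textbf{Positive characteristic.}\quad
Both statements fail in characteristic $p$. The standard example is due to Bays and Zilber \cite[Note~2.4]{bhmw}. For every power $q$ of $p$, the surface $x_1+x_2=x_3+x_4=1$ in $\Gm^4$ contains the curve
\[
X_q=\bigl\{(t,\,1-t,\,t^q,\,(1-t)^q)\bigr\}.
\]
This curve lies in a two-dimensional subtorus, so it is atypical. The characters constant on $X_q$ are generated by $(q,0,-1,0)$ and $(0,q,0,-1)$, and no nontrivial character is constant on two of these curves.

The problem is therefore to describe the infinite set of subtori that a given variety produces. For the Mordell--Lang problem the analogous question was answered by Moosa and Scanlon \cite{ms} in terms of Frobenius orbits. We answer it for unlikely intersections, with no hypothesis on $V$ or on $p$.

\medskip
\noindent\textbf{Main result.}\quad
Let $K_0\subset K$ be algebraically closed fields of characteristic $p$. For an irreducible subvariety $X\subset\mathbb G_{m,K}^n$, set
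\[
\Lambda(X):=\{a\in\Z^n: x^a \text{ is constant on $X$, with value in }K_0\},
\qquad
\df(X):=n-\rk\Lambda(X)-\dim X.
\]
Thus the \emph{defect} $\df(X)$ is the codimension of $X$ in the smallest coset defined over $K_0$ that contains it. Following Habegger and Pila \cite{hp}, we call $X\subset V$ \emph{$K_0$-optimal} if $\df(Y)>\df(X)$ for every irreducible $Y$ with $X\subsetneq Y\subset V$.

An integer is \emph{$N$-sparse} if it is a sum of at most $N$ terms $\pm p^j$ with $j\ge0$. A vector is $N$-sparse if its entries are. A subgroup $\Lambda\subset\Z^n$ is $N$-sparse if $\Lambda\otimes\Q$ is spanned by $N$-sparse vectors.

\begin{thmA}
Let $V\subset\mathbb G_{m,K}^n$ be a closed subvariety. There exists $N$ such that $\Lambda(X)$ is $N$-sparse for every $K_0$-optimal subvariety $X\subset V$.

If $K_0=K$ and $V$ is defined by equations of degree at most $D$, then $N$ depends only on $p$, $n$ and $D$.
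\end{thmA}

In particular, there are finitely many matrices with entries in a polynomial ring over $\Z$ such that each $\Lambda(X)\otimes\Q$ is the row space of one of them, evaluated at powers of $p$. The cosets defined over $\overline\F_p$ are exactly the torsion cosets. So the case $K_0=\overline\F_p$ is the analog of CIT, and the case $K_0=K$ is the analog of weak CIT.

We give three consequences in Section~\ref{s:applications}. Every atypical component satisfies a nontrivial sparse relation. Schinzel's conjecture on common zeros of lacunary polynomials holds in characteristic $p$, with sparse relations in place of bounded ones. Finally, the number of lattices $\Lambda(X)$ of height at most $H$ is bounded by a power of $\log H$.

\begin{rmk}
Theorem~A concerns the subtori and makes no assertion about the translations. These cannot be finite in number, even for $K_0=\overline\F_p$: every $\overline\F_p$-point of the line $x_1+x_2=1$ is optimal. Our proof gives no value for $N$.
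\end{rmk}

\begin{rmk}
Sums of several powers of $p$ do occur. Let $\ell>h$, let $\alpha_1,\ldots,\alpha_\ell\in\F_q$ be distinct, and let $C\subset\Gm^\ell$ be the line $(t-\alpha_1,\ldots,t-\alpha_\ell)$. Let $W\subset\Gm^\ell$ be the closure of the set of products of $h$ points of $C$. If $a$ is any sum of $h$ powers of $q$, then $\{(c,c^a):c\in C\}$ is an atypical curve in $C\times W$. Its relations are the vectors $(ab,-b)$ with $b\in\Z^\ell$.
\end{rmk}

\medskip
\noindent\textbf{Strategy of the proof.}\quad
Suppose that the theorem fails along a sequence $X_i$, and let $x$ be the ultraproduct of their generic points. Let $d$ be the dimension of the $X_i$, and let $r$ be the dimension of the cosets that they span. The nonstandard powers of $p$ act on the ultraproduct as commuting field automorphisms. They also generate a subfield $F$ of the nonstandard rationals, and the $F$-linear multiplicative relations among the coordinates of $x$ correspond to the sparse ones. Our main step is the inequality
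\begin{equation}\label{e:intro}
\text{(difference transcendence degree of $x$)}\ \ge\ d+\dim_F(x)-r,
\end{equation}
proved in Theorem~\ref{t:as}. Each relation that is not accounted for by sparse ones thus raises the difference transcendence degree by one. This produces a larger subvariety of $V$ with no larger defect, contrary to optimality.

To prove \eqref{e:intro}, we filter the ultraproduct according to how many $p$-th roots can be extracted from an element, counted up to a standard integer. We call the steps of this filtration \emph{scales}. At a single scale the exponents can be replaced by $p$-adic integers, and the inequality is a known form of Ax's theorem (Proposition~\ref{p:one-scale}). This would suffice if the $F$-span of $x$ had an orthogonal basis for the filtration. It need not have one, because the digits of an exponent may be spread over infinitely many scales.

There are two cases. If the scales of the digits stay bounded, they approach a cut. Removing digits one block at a time can then lower the dimension of a locus only finitely often, and this forces the locus to be a torus (Lemma~\ref{l:cut}). If the scales are unbounded, we deform finitely many Frobenius twists of $x$ while keeping all the others fixed. These deformations generate large tori (Lemma~\ref{l:moves}), and the algebraic relations at sufficiently deep scales are invariant under them (Lemma~\ref{l:deep}). An induction on $\dim_F(x)$ combines the two cases.

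\medskip
\noindent\textbf{Earlier works.}\quad
Masser \cite{masser} formulated a finiteness conjecture for curves in $\Gm^n$ in characteristic $p$, under a hypothesis that excludes the Frobenius, and proved cases of it. Frobenius orbits describe the points of a variety in a \emph{fixed} finitely generated group, by work of Moosa--Scanlon \cite{ms} and Derksen--Masser \cite{dm}. The descent on dimension in Lemma~\ref{l:cut} is of the kind used in that subject; see also \cite{av}.

The closest work is Kowalski's \cite{kow26}, which builds on \cite{kow19}. He proves the single-scale inequality, and applies it to $p$-adic limits of relation lattices in an ultraproduct. This yields a substitute for weak CIT that suffices to construct green fields. We use both the inequality and the ultraproduct method. A $p$-adic limit retains only the lowest digits of a relation, whereas Theorem~A controls all of them. Section~6 of \cite{kow26} discusses open problems on unlikely intersections in characteristic $p$, including a form of weak CIT due to Bays. We make no claim about the precise relation between those formulations and ours.

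In Lemma~\ref{l:deep} we pass from the constancy of an object attached to a generic point to its invariance under translations. This technique is used in the proofs of Ax--Schanuel theorems by Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{bcfn} and, in characteristic $p$, by Binyamini--Novikov--Saettone \cite{bns}. The comparison of difference varieties with their Frobenius specializations is due to Hrushovski \cite{hrushovski}. We need only an elementary inequality of this type, which we prove for several Frobenius powers at once.

\medskip
\noindent\textbf{Future directions.}\quad
It would be useful to have an explicit $N$, and to know whether it can be chosen independently of $p$ when $K_0=K$. One also expects a version for semiabelian varieties over finite fields, with powers of the Frobenius endomorphism in place of powers of $p$. We do not address these questions.

\medskip
\noindent\textbf{Organization of the paper.}\quad
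Section~2 sets up the ultraproduct, the difference transcendence degree and the scales, and treats a single scale. Section~3 proves the two independence lemmata and the inequality \eqref{e:intro}, and then deduces Theorem~A and its consequences.

\subsubsection*{Conventions}
Varieties are reduced but may be reducible. Vector spaces inside multiplicative groups are written multiplicatively, and $z^f=\prod_iz_i^{f_i}$ for tuples. Two extensions of a field are \emph{free} if they are algebraically independent over it. Over an algebraically closed field this is equivalent to linear disjointness.

\section{Frobenius twists in an ultraproduct}

\subsection{Sparse exponents}

\subsubsection{Twists}
Fix a nonprincipal ultrafilter on $\N$. For each $i$, let $k_i\subset\Omega_i$ be algebraically closed fields of characteristic $p$, with $\Omega_i$ of infinite transcendence degree over $k_i$. Let $k\subset\Omega$ be their ultraproducts, and let $\Z^*\subset\Q^*$ be the ultrapowers of $\Z\subset\Q$. An \emph{internal} object is an ultraproduct of objects indexed by $i$. Unless stated otherwise, algebraic dependence and transcendence degree in $\Omega$ have their ordinary meaning.

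The group $\Omega^\times/k^\times$ is a $\Q^*$-vector space. We identify its elements with representatives whenever the choice does not matter.

The quotient $\Gamma_\infty:=\Z^*/\Z$ is a divisible ordered abelian group. The \emph{size} $|a|\in\Gamma_\infty$ of a nonzero $a\in\Q^*$ is the class of $-\operatorname{ord}_p(a)$, and $|0|=-\infty$. For a subgroup $\Delta\subset\Gamma_\infty$, set
\[
P_\Delta:=\{q=p^j: j\in\Z^*,\ |q|\in\Delta\}.
\]
Each $q\in P_\Delta$ defines an automorphism $z\mapsto z^q$ of $\Omega$, which we call a \emph{$\Delta$-twist}. A subfield is \emph{$\Delta$-stable} if it is preserved by all $\Delta$-twists.

We write $q_\gamma$ for a chosen power of $p$ of size $\gamma$, with $q_0=1$. Two choices differ by a standard power of $p$, so the choice does not affect algebraic dependence. On any given finitely generated subgroup, we can choose $\gamma\mapsto q_\gamma$ to be a homomorphism.

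Let $R_\Delta\subset\Q^*$ be the $\Q$-span of $P_\Delta$, and let $F_\Delta$ be its fraction field. For $c_\gamma\in\Q$ we have
\[
\Bigl|\sum c_\gamma q_\gamma\Bigr|=\max\{\gamma:c_\gamma\ne0\}.
\]
In particular, the $q_\gamma$ with $\gamma\in\Delta$ form a $\Q$-basis of $R_\Delta$.

\subsubsection{Difference transcendence degree}
Let $C\supset k$ be a $\Delta$-stable subfield. We write $C\langle z\rangle$ for the field generated over $C$ by the $\Delta$-twists of a tuple $z$. The tuple is \emph{$\Delta$-independent} over $C$ if the elements $z_j^{q_\gamma}$, for $\gamma\in\Delta$, are algebraically independent over $C$.

If $\Delta$ is finitely generated, this is transformal independence for finitely many commuting automorphisms, and it defines a pregeometry \cite[Chapter~4]{levin}. In general the closure operator is the directed union of those of the finitely generated subgroups, so we again have a pregeometry. Its dimension is denoted by $\td_\Delta(z/C)$, and it is additive in towers. For a finite tuple it is attained on every sufficiently large finitely generated subgroup. An $F_\Delta$-linear combination of $z$ is $\Delta$-algebraic over $C\langle z\rangle$, so $\td_\Delta$ depends only on the $F_\Delta$-span.

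\begin{lem}\label{l:free}
Let $C\subset C'$ be algebraically closed $\Delta$-stable fields such that every element of $C'\setminus C$ is $\Delta$-independent over $C$. If $z$ is a finite tuple with $\td_\Delta(z/C)=\td_\Delta(z/C')$, then $C\langle z\rangle$ and $C'$ are free over $C$.
\end{lem}

\begin{proof}
Let $h$ be the common degree, and let $W$ be the locus over $C'$ of finitely many twists of $z$. We show that $W$ is defined over $C$. We may replace $\Delta$ by a large finitely generated subgroup.

Let $z^{(1)},\ldots,z^{(j)}$ be the copies of $z$ in the fraction field of the $j$-th tensor power of $C'\langle z\rangle$ over $C'$. This is a difference field for the diagonal action of the $q_\gamma$. The equations of $W$ can be recovered by interpolation from sufficiently many independent generic points. Hence, for large $j$, every element $b$ of the field of definition of $W$ lies in $C\langle z^{(1)},\ldots,z^{(j)}\rangle$. Therefore
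\[
jh\ge\td_\Delta(z^{(1)},\ldots,z^{(j)}/C)\ge\td_\Delta(b/C)+\td_\Delta(z^{(1)},\ldots,z^{(j)}/C')=\td_\Delta(b/C)+jh.
\]
By hypothesis, $b\in C$.
\end{proof}

\subsubsection{Frobenius polynomials}
A \emph{Frobenius polynomial} is a finite sum of terms $cZ^a$, where $c\in k$ and the entries of $a$ lie in the ring $\Z[P_{\Gamma_\infty}]$. A suitable twist of it is an internal Laurent polynomial. A tuple in $\Omega^\times$ is $\Gamma_\infty$-independent over $k$ if and only if no nonzero Frobenius polynomial vanishes on it.

\begin{lem}\label{l:dimension}
Let $z\in(\Omega^\times)^l$ and $h=\td_{\Gamma_\infty}(z/k)$. There is an internal irreducible $k$-subvariety $\cY\subset\Gm^l$ through $z$, with $\dim\cY\ge h$, such that every Frobenius polynomial vanishing at $z$ vanishes on $\cY$.
\end{lem}

\begin{proof}
Write $z=(z',z'')$, where $z'$ is $\Gamma_\infty$-independent of length $h$. For each of the $l-h$ coordinates $z''_j$, choose a Frobenius polynomial $f_j(Z',Z''_j)$ vanishing at $z$ with $f_j(z',Z''_j)\neq0$. Let $\cY$ be an internal component through $z$ of their common zeros. By Krull's theorem, $\dim\cY\ge h$.

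Let $y=(y',y'')$ be the ultraproduct of generic points of the varieties that make up $\cY$. An internal regular function on the perfection of $\cY$ that vanishes at $y$ also vanishes at $z$. In particular $f_j(y',Z''_j)\ne0$, so $k\langle y\rangle$ is $\Gamma_\infty$-algebraic over $k\langle y'\rangle$.

Suppose that $g$ is a Frobenius polynomial with $g(z)=0$ and $g(y)\neq0$. Then there is a relation
\[
h_0(y')g(y)^{e_0}+\cdots+h_s(y')g(y)^{e_s}=0
\]
with nonzero Frobenius polynomials $h_j$ and exponents $e_0<\cdots<e_s$ in $\Z[P_{\Gamma_\infty}]$. Dividing by $g(y)^{e_0}$ and specializing to $z$ gives $h_0(z')=0$. This contradicts the independence of $z'$.
\end{proof}

\subsection{Scales}

\subsubsection{Running notation}\label{ss:running}
Fix $x=(x_i)\in(\Omega^\times)^n$ and put $L_i:=k_i(x_i)$. Let $d$ be the transcendence degree of $L_i/k_i$, and let $r$ be the rank of the subgroup of $L_i^\times/k_i^\times$ generated by the coordinates of $x_i$. Both are constant for almost all $i$. Set
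\[
c:=r-d.
\]
Let $\cK\subset E$ be the ultraproducts of the separable closures and of the algebraic closures of the $L_i$. Let $M\subset E^\times/k^\times$ be the $\Q^*$-span of the coordinates of $x$.

For $z\in E\setminus k$ there is a largest $j\in\Z^*$ with $z\in\cK^{p^j}$. The \emph{size} $|z|\in\Gamma_\infty$ is the class of $-j$, and elements of $k$ have size $-\infty$. We have $|z^a|=|z|+|a|$ for $a\in\Q^*$. The set
\[
E_{\le s}:=\{z\in E:|z|\le s\}
\]
is the perfect closure of a separably closed field, so it is an algebraically closed field.

For a convex subgroup $\Delta\subset\Gamma_\infty$, define the algebraically closed $\Delta$-stable fields
\[
C_\Delta:=\{z\in E:|z|<\gamma\text{ for all }\gamma\in\Delta\},
\qquad
E_\Delta:=\bigcup_{\gamma\in\Delta}E_{\le\gamma}.
\]
Let $M_\Delta$ be the image of $M\cap E_\Delta$ in $E_\Delta^\times/C_\Delta^\times$. It is an $F_\Delta$-vector space, and its nontrivial elements have sizes in $\Delta$. Note that $C_{\Gamma_\infty}=k$ and $M_{\Gamma_\infty}=M$.

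An element of $E\setminus k$ is transcendental over the field of elements of smaller size. Consequently, if $\Delta$ is any subgroup and $C$ is a $\Delta$-stable field defined by an upper bound on the size, then every element of $E\setminus C$ is $\Delta$-independent over $C$. This verifies the hypothesis of Lemma~\ref{l:free} each time that we use it.

\subsubsection{A single scale}
The next lemma is a form of Kowalski's inequality \cite[Corollary~2.3]{kow26}. We include a proof. In it, $q$ runs through the standard powers of $p$.

\begin{lem}\label{l:ax}
Let $\cK$ be a field of characteristic $p$ such that $C=\bigcap_q\cK^q$ is algebraically closed. Let $z\in(\cK^\times)^m$ be multiplicatively independent modulo $C^\times$. Suppose that $z$ spans a $\Z_p$-module of rank at most $r$ in $\varprojlim\cK^\times/\cK^{\times q}$, and that $C(z)$ contains $d$ elements which are $p$-independent in $\cK$. Then $\td(z/C)\ge m-r+d$.
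\end{lem}

\begin{proof}
Put $J:=C(z)$ and $e:=\td(z/C)$. The group $J^\times/C^\times$ is free abelian, so we may replace $z$ by a basis of the saturation of its span there. Then the forms $\dlog z_j\in\Omega^1_J$ are linearly independent over $C$. Indeed, take a shortest relation with one coefficient equal to $1$. The Cartier operator shows that its coefficients lie in $\F_p$, so a primitive monomial in $z$ is a $p$-th power in $J$, a contradiction.

The inverse limit is torsion-free. So the $\Z_p$-relations on $z$ form a direct summand of $\Z_p^m$, with a basis $\lambda_1,\ldots,\lambda_s$, where $s\ge m-r$. Let $w_j=z^{b_j}$, where $b_j\in\Z^m$ is congruent to $\lambda_j$ modulo a sufficiently high power of $p$. The fields
\[
J_q:=J^q(w_1,\ldots,w_s)\subset\cK^q
\]
do not depend on this choice, and $J_{pq}=J_q^p(w)$. Hence the degrees $[J_q:J_{pq}]$ are nonincreasing, and they equal some $p^{e-u}$ for all $q\ge q'$. The $d$ elements in the statement give $[J:J_q]\ge q^d$. Therefore $u\le e-d$, and it remains to show that $s=u$.

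Put $J':=J_{q'}$. Then $J_{q'q}=J'^q(w)$ has degree $q^u$ over $J'^q$. Taking $q=p$, we may assume that $\dlog w_1,\ldots,\dlog w_u$ form a basis of the span of the $\dlog w_j$ in $\Omega^1_{J'}$. These forms do not depend on the $b_j$. Comparing degrees gives $J_{q'q}=J'^q(w_1,\ldots,w_u)$. Write $w_j$ as a polynomial in $w_1,\ldots,w_u$ over $J'^q$ and differentiate. We find that the coordinates of $\dlog w_j$ in our basis lie in $J_{q'q}\subset\cK^q$. As $q$ is arbitrary, they lie in $C$.

If $s>u$, we obtain a $C$-linear relation among the $\dlog w_j$ in $\Omega^1_J$. This is impossible, because the $\lambda_j$ are independent modulo $p$.
\end{proof}

\begin{prop}\label{p:one-scale}
For every finite-dimensional $\Q$-subspace $S\subset M_0$, we have $\td(S/C_0)\ge\dim S-c$.
\end{prop}

\begin{proof}
The field $C_0$ is the intersection of the $\cK^q$ for standard $q$. For each $i$, choose a basis of the saturation of the span of $x_i$ in $L_i^\times/k_i^\times$, and let $\tau=(\tau_1,\ldots,\tau_r)$ be the resulting tuple in $\cK$. These bases generate the fields $L_i$, so $d$ of the $\tau_j$ are $p$-independent in $\cK$. They are also independent modulo $p$-th powers, so $\tau^a\in\cK^{p^j}$ if and only if $\min_l\operatorname{ord}_p(a_l)\ge j$.

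The quantity $\dim S-\td(S/C_0)$ does not decrease when $S$ is enlarged. We may therefore assume that $S$ has a basis $z$ containing $\tau$. After raising them to standard powers of $p$, the other basis elements have the form $\tau^a$ with all $\operatorname{ord}_p(a_l)\ge0$. Such an exponent has a residue in $\Z_p^r$. Hence the image of $z$ in $\varprojlim\cK^\times/\cK^{\times q}$ lies in the $\Z_p$-span of $\tau$, and Lemma~\ref{l:ax} applies.
\end{proof}

\section{Ax--Schanuel and Zilber--Pink}

In Sections~\ref{s:unbounded}--\ref{s:inequality}, $\Gamma$ denotes a nonzero convex subgroup of $\Gamma_\infty$ unless stated otherwise. We write $C=C_\Gamma$ and $F=F_\Gamma$. Twists are $\Gamma$-twists, elements are taken in $E_\Gamma$, and elements of $C$ are assigned size $-\infty$. The \emph{lower twists} of a tuple $w$ are the $w^q$ with $|q|<0$.

\subsection{Unbounded scales}\label{s:unbounded}

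\subsubsection{Moves}
Let $z\in(E_\Gamma^\times)^m$ be $F$-linearly independent modulo $C^\times$. Consider the point
\[
\bz:=(z^{q_\gamma})_{\gamma\in\Gamma}
\quad\text{of}\quad
\bT:=\prod_{\gamma\in\Gamma}\Gm^m,
\]
and let $\bV\subset\bT$ be its locus over $C$. For a finite set $\Phi\subset\Gamma$, let $\bT_\Phi$ be the torus of points supported on $\Phi$. A \emph{move} is an irreducible subvariety $Y$ of some $\bT_\Phi$, defined over $E_\Gamma$, such that $1\in Y$ and $\bz Y\subset\bV$.

\begin{lem}\label{l:moves}
For a suitable choice of the $q_\gamma$, there are finitely many moves such that the group they generate contains a torus which is supported on $\{\gamma\ge0\}$ and surjects onto $\bT_{\{0\}}$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to a finitely generated subgroup.}
Let $z'\subset z$ be a $\Gamma$-transcendence basis over $C$. Choose a subgroup $\Delta\simeq\Z^\rho$ of $\Gamma$, with $\rho\ge1$, such that $z$ is $\Delta$-algebraic over the field generated by the $\Delta$-twists of $z'$. Take $\gamma\mapsto q_\gamma$ to be a homomorphism on $\Delta$.

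Let $C'$ be the algebraic closure of $C(z^{q_\gamma}:\gamma\notin\Delta)$. It is $\Delta$-algebraic over the field generated by the corresponding twists of $z'$. Hence $z'$ remains $\Delta$-independent over $C'$. By Lemma~\ref{l:free}, $\bV$ is the product of the locus $\bV_\Delta$ of $\bz|_\Delta$ and the locus of the remaining coordinates. So it suffices to construct moves for $\bV_\Delta$.

\emph{Step 2: finitely many equations.}
A \emph{translate} of a polynomial by $\eta\in\Delta$ is obtained by shifting its variables by $\eta$ and twisting its coefficients by $q_\eta$. We claim that there are finitely many pairs $(f,I)$ of polynomials over $C$, with $f(\bz)=0$ and $I(\bz)\ne0$, with the following property. A point lies in $\bV_\Delta$ as soon as all translates of the $f$ vanish there and no translate of an $I$ does.

This is the usual construction of a characteristic set. Order the variables $Z_{\gamma,j}$, for $\gamma\in\N^\rho$, first by the total degree of $\gamma$ and then lexicographically. Let $e(\gamma,j)\le\infty$ be the degree of $z_j^{q_\gamma}$ over the field generated by the earlier coordinates. Then $e(\gamma+\eta,j)\le e(\gamma,j)$ for $\eta\in\N^\rho$. By Dickson's lemma, there are finitely many variables of finite degree such that every variable of finite degree is a translate of one of them by an element of $\N^\rho$, and has the same degree as that one. Let the $f$ be their minimal polynomials with denominators cleared, and let the $I$ be the leading coefficients.

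Let $g$ vanish at $\bz|_\Delta$. After a translation, it involves only indices in $\N^\rho$. Multiplying by translates of the $I$ and dividing by translates of the $f$, we reduce $g$ to a polynomial of degree less than $e(\gamma,j)$ in each $Z_{\gamma,j}$. This remainder vanishes at $\bz$, so it is zero. The claim follows.

\emph{Step 3: construction of moves.}
Let $\Phi\subset\Z^\rho$ be a cube. Let $\partial\Phi$ be its boundary layer, of a fixed width larger than the diameters of the supports of the $f$, and put $\Phi^\circ:=\Phi\setminus\partial\Phi$. Let $C(\Phi)$ be the algebraic closure of $C(\bz|_{\partial\Phi})$. Let $Y_\Phi\subset\bT_{\Phi^\circ}$ be the locus of $\bz|_{\Phi^\circ}$ over $C(\Phi)$, divided by the point $\bz|_{\Phi^\circ}$.

A translate of some $f$ is either supported in $\Phi$ or involves no variable of $\Phi^\circ$. In both cases it vanishes on $\bz Y_\Phi$. Only finitely many translates of the $I$ involve $\Phi^\circ$, and none vanishes at $\bz$. By Step~2, a dense open subset of $\bz Y_\Phi$ lies in $\bV$. Hence $Y_\Phi$ is a move.

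\emph{Step 4: the generated tori.}
The cocharacters of the tori generated by the $Y_\Phi$, for all cubes $\Phi$, span an $R_\Delta$-submodule of $R_\Delta^m$. Suppose that its rank is less than $m$. Then there is a nontrivial character $\nu$ all of whose translates are trivial on every $Y_\Phi$. If the translate of $\nu$ by $\eta$ is supported in $\Phi$, then $\nu(\bz)^{q_\eta}\in C(\Phi)$. Since $\nu(\bz)\notin C$, these elements are algebraically independent over $C$. For a cube of side $\ell$ there are $\ell^\rho-O(\ell^{\rho-1})$ of them, whereas $\td(C(\Phi)/C)=O(\ell^{\rho-1})$. This is a contradiction.

So the submodule contains $bR_\Delta^m$ for some $b\neq0$. After a translation, the least element of the support of $b$, for the order of $\Gamma$, is $0$. The cocharacters obtained by multiplying the standard basis by $b$ span the required torus, and they involve finitely many cubes.
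\end{proof}

\subsubsection{Relations at deep scales}
Fix the $q_\gamma$ as in Lemma~\ref{l:moves}. Let $A$ be the group of characters of $\bT$ supported on $\{\gamma\le0\}$, and let $A^-$ be the subgroup supported on $\{\gamma<0\}$. For $s\in\Gamma$, set
\[
A_s:=\{\chi\in A:|\chi(\bz)|\le s\}.
\]

\begin{lem}\label{l:deep}
The following holds for all sufficiently small $s$. If $\chi_1,\ldots,\chi_l\in A_s$ are linearly independent modulo $A^-$, then the $\chi_j(\bz)$ are algebraically independent over $C(\chi(\bz):\chi\in A_s\cap A^-)$.
\end{lem}

\begin{proof}
Let $I_s\subset C[A_s]$ be the ideal of elements vanishing at $\bz$, and let $\bW_s\subset\bT$ be its zero set. These sets grow as $s$ decreases. Choose a finite $\Phi$ supporting the moves of Lemma~\ref{l:moves}.

Call an irreducible $C$-subvariety $Z\subset\bT_\Phi$ \emph{admissible} if $1\in Z$ and $\bz Z\subset\bW_s$ for some $s$. The point $1$ is admissible. Choose an admissible $Z$ of maximal dimension. Since $Z$ and $\bW_s$ are defined over $C$, and $\bz$ is generic in $\bV$, we have $\bV Z\subset\bW_s$.

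Let $Y$ be one of our moves. Then $\bz YZ\subset\bW_s$ for all small $s$. The variety $Y$ is defined over $C(b)$ for a finite tuple $b$ in $E_\Gamma$. The locus of $b$ over $E_{\le s}$ is independent of $s$ for small $s$, because its dimension is monotone and bounded. Its field of definition then lies in $\bigcap_sE_{\le s}=C$. Thus $C(b)$ and $E_{\le s}$ are linearly disjoint over $C$ for small $s$.

For such an $s$ and $g\in I_s$, the Laurent polynomial $y\mapsto g(\bz y)$ on $\bT_\Phi$ has coefficients in $E_{\le s}$ and vanishes on $YZ$. Expand it in a $C$-basis of $E_{\le s}$. By linear disjointness, each component vanishes on $YZ$, and hence on the smallest $C$-variety $Z'$ containing $YZ$. So $Z'$ is admissible. It contains $Z$, and therefore $Z'=Z$.

It follows that $Z$ is stable under translation by each of our moves. Hence $Z$ contains the torus of Lemma~\ref{l:moves}. The characters in $A$ see only the component of this torus at $\gamma=0$. Thus, for small $s$,
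\[
g(\bz y)=0\qquad\text{for all }g\in I_s\text{ and }y\in\bT_{\{0\}}.
\]
This says that $I_s$ is homogeneous for the grading by $A/A^-$. Distinct monomials in $\chi_1,\ldots,\chi_l$ have distinct degrees, and the lemma follows.
\end{proof}

\subsection{Scales approaching a cut}\label{s:cut}

Let $\Delta\subsetneq\Gamma$ be a convex subgroup, and write $\|z\|$ for the class of $|z|$ in $\Gamma/\Delta$. Let $S\subset M_\Gamma$ be an $F$-subspace of finite dimension. Let $S_\Delta\subset M_\Delta$ be the image of $\{z\in S:\|z\|\le0\}$, and let $u$ be a tuple in $S$ lifting an $F_\Delta$-basis of $S_\Delta$.

Every $f\in F$ with $|f|\le0$ can be written as $f'+f''$ with $f'\in F_\Delta$ and $\|f''\|<0$. For a tuple of such exponents,
\begin{equation}\label{e:residue}
u^f\equiv u^{f'}\pmod{C_\Delta^\times}.
\end{equation}
In particular $u$ is $F$-linearly independent, and $\dim S_\Delta\le\dim S$.

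Let $B_0$ be the $F_\Delta$-span of $u$. For $t\in\Gamma/\Delta$, put $B_t:=B_0^q$, where $\|q\|=t$. Every $z\in S$ with $\|z\|=t$ satisfies $\|z/b\|<t$ for some $b\in B_t$. Let $\cB$ be the $\Q$-span of the $B_t$ with $t\le0$.

By the finite character of dependence, we can choose $t_0<0$ such that the field
\[
D:=\{z:\|z\|\le t_0\}
\]
satisfies $\td_\Delta(u/D)=\td_\Delta(u/C_\Delta)$.

\begin{lem}\label{l:cut}
Let $y$ be a finite tuple in $S$ with all $\|y_j\|\le0$. If $y$ is $\Q$-linearly independent modulo $\cB\cdot(S\cap D)$, then it is algebraically independent over $D(\cB)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:free} to the finite subsets of $B_0$ containing $u$. It shows that $D(B_0)$ and $C_\Delta$ are free over $D$. Twisting, we obtain for $t_0<t\le0$ that
\begin{equation}\label{e:blocks}
\text{$B_t$ is free from $\{z:\|z\|<t\}$ over $D$, and so over any intermediate field.}
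\end{equation}

We argue by induction on the length of $y$. For each $j$, set
\[
U_j:=\{t\in\Gamma/\Delta:\|y_j/b\|\le t\text{ for some }b\in\cB\}.
\]
This set is upward closed, contains $0$ and does not contain $t_0$. It has no least element, since an approximation with error $t\le0$ can be improved using $B_t$. Let $U$ be the smallest of the $U_j$, and let
\[
D':=\{z:\|z\|\notin U\}\supset D.
\]
The elements of the $\Q$-span of $y$ that lie in $\cB\cdot(S\cap D')$ form a proper subspace. They are algebraic over $D'(\cB)$, and the induction hypothesis applies to a basis of that subspace. It therefore suffices to show that a basis $v=(v_1,\ldots,v_l)$ of a complement is algebraically independent over $D'(\cB)$.

For $t\in U$ with $t\le0$, write $v=b_tv_t$ coordinatewise. Here the entries of $b_t$ lie in the span of the $B_{t'}$ with $t<t'\le0$, and the entries of $v_t$ satisfy $\|\cdot\|\le t$. Let $W_t\subset\Gm^l$ be the locus of $v_t$ over $D'$.

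Let $t'<t$ be in $U$. Applying \eqref{e:blocks} successively, we see that $v_t/v_{t'}=b_{t'}/b_t$ is free from $v_{t'}$ over $D'$. Let $Y_{t,t'}$ be its locus over $D'$. Then $W_t$ is the closure of $Y_{t,t'}W_{t'}$, so $\dim W_{t'}\le\dim W_t$. Fix $t$ with $\dim W_t$ minimal. Then $W_t=aW_{t'}$ for every $t'<t$ in $U$ and every $a\in Y_{t,t'}$. Hence $Y_{t,t'}$ lies in a coset of the stabilizer of $W_t$.

Suppose that a nontrivial character $\chi$ is trivial on this stabilizer. Then $\chi(v_t/v_{t'})\in D'$, and so $\|\chi(v_t)\|\le t'$ for all $t'<t$ in $U$. Since $U$ has no least element, $\chi(v_t)\in D'$. Thus $\chi(v)\in\cB\cdot(S\cap D')$, contrary to the choice of $v$. We conclude that $W_{t'}=\Gm^l$ for all $t'\le t$ in $U$.

Finally, take finitely many of the spaces $B_{t''}$ with $t''\le0$. Those with $t''\notin U$ lie in $D'$. Choose $t'\in U$ smaller than $t$ and than the remaining indices. By \eqref{e:blocks}, $v_{t'}$ is algebraically independent over the field generated by $D'$ and the $B_{t''}$ with $t'<t''\le0$. The same is then true of $v=b_{t'}v_{t'}$.
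\end{proof}

\subsection{The inequality}\label{s:inequality}

\subsubsection{Almost orthogonal bases}
Let $S\subset M_\Gamma$ be an $F$-subspace of dimension $m$, and let $\delta>0$ be in $\Gamma$. A basis $z$ of elements of size $0$ is \emph{$\delta$-orthogonal} if
\[
|z^f|\ge\max_j|f_j|-\delta\qquad\text{for all }f\in F^m.
\]
We call $S$ \emph{separated} if it has such a basis for some $\delta$. In that case every basis satisfies an inequality of this form, with some other constant.

\begin{lem}\label{l:bases}
\begin{enumerate}
\item Let $S'$ be a maximal separated subspace of $S$. For every $y\in S$ and $s\in\Gamma$, there is $a\in S'$ with $|y/a|\le s$.
\item If $S$ has a $\delta$-orthogonal basis, then it has a $\delta/2$-orthogonal basis.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a subspace $S'$ has a $\delta'$-orthogonal basis, that $|y|=0$, and that $|y/a|\ge-\eta$ for all $a\in S'$. Then $|ay^f|\ge|f|-\eta$. Since $|a|\le\max(|ay^f|,|f|)$, we also have $|ay^f|\ge|a|-\eta$. So adjoining $y$ gives a $(\delta'+\eta)$-orthogonal basis of the larger space. This proves (1).

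For (2), let $z$ be $\delta$-orthogonal, let $S_j$ be the span of $z_1,\ldots,z_j$, and put $\eta:=\delta/2m$. The sizes $|z_{j+1}/a|$, for $a\in S_j$, include $0$ and are at least $-\delta$. So one of them exceeds each of the others by at most $\eta$. Twist the corresponding element $z_{j+1}/a$ to size $0$. Applying the first paragraph $m$ times, we see that these elements form an $m\eta$-orthogonal basis.
\end{proof}

\subsubsection{Ax--Schanuel for all Frobenius twists}
We call a tuple $w$ \emph{triangular} over a field if it is algebraically independent over the field obtained by adjoining the lower twists of $w$. A tuple that is triangular over $C$ is $\Gamma$-independent over $C$.

\begin{thm}\label{t:as}
Let $\Gamma\subset\Gamma_\infty$ be any convex subgroup, and let $S\subset M_\Gamma$ be an $F_\Gamma$-subspace of finite dimension $m$. Then
\[
\td_\Gamma(S/C_\Gamma)\ge m-c.
\]
\end{thm}

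\begin{proof}
The case $\Gamma=0$ is Proposition~\ref{p:one-scale}. For $\Gamma\neq0$ and $S$ separated, we prove a stronger statement:
\begin{itemize}
\item[$(*)$] There are $\delta>0$ and a tuple of at least $m-c$ elements of $S$, each of size at most $0$, which is triangular over $E_{\le-\delta}$.
\end{itemize}
We use induction on $m$, for all $\Gamma$ at once. The case $m=0$ is trivial. In each dimension we treat the spaces that are not separated first.

\emph{Step 1: $S$ is not separated.}
Let $S'\subsetneq S$ be a maximal separated subspace, of dimension $m'$. Let $w$ and $\delta$ be given by $(*)$ for $S'$. The tuple $w$ is $\Gamma$-independent, so it extends to a basis $z'$ of $S'$. Choose $\delta'>0$ with $|z'^f|\ge\max_j|f_j|-\delta'$ for all $f$. Extend $z'$ to a basis $z=(z',z'')$ of $S$ with all $|z''_j|<-\delta'$. Choose $s<-\delta'$ such that Lemma~\ref{l:deep} holds for $z$ and $s$.

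By Lemma~\ref{l:bases}(1), there are $a_j\in S'$ with $|z''_j/a_j|\le s-\delta$. Then $|a_j|<-\delta'$, so the coordinates of $a_j$ in the basis $z'$ have negative size. Let $b\in R_\Gamma$ be a common denominator of these coordinates with $|b|=0$. After multiplying $b$ by a positive integer, we have
\[
y_j:=(z''_j/a_j)^b=\chi_j(\bz)
\]
for characters $\chi_j\in A_s$ which are linearly independent modulo $A^-$. Put $\tilde w:=w^{q_s}$.

Each lower twist of an entry of $y$ or of $\tilde w$ has a positive power of the form $\chi(\bz)$, up to $C^\times$, with $\chi\in A_s\cap A^-$. By Lemma~\ref{l:deep}, $y$ is algebraically independent over the field generated by $C$ and these lower twists. On the other hand, $\tilde w$ is triangular over $E_{\le s-\delta}$, which contains $y$ and its lower twists. So $(\tilde w,y)$ is triangular over $C$. Its length is at least $(m'-c)+(m-m')=m-c$.

\emph{Step 2: $S$ is separated.}
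By Lemma~\ref{l:bases}(2), there is a convex subgroup $\Delta\subsetneq\Gamma$ such that $S$ has a $\delta$-orthogonal basis exactly when $\delta>\Delta$. We use the notation $S_\Delta$, $u$, $\cB$, $t_0$, $D$ of Section~\ref{s:cut}, with $u$ chosen of size $0$. Put $m':=\dim S_\Delta\le m$.

Suppose that $m'=m$ and $\Delta\ne0$. Then $S_\Delta$ is not separated, for otherwise \eqref{e:residue} would give a $\delta$-orthogonal basis of $S$ with $\delta\in\Delta$. So in every case the theorem is already known for $S_\Delta$, by induction, by Step~1 or by Proposition~\ref{p:one-scale}. Hence a subtuple $u'\subset u$ of length at least $m'-c$ is $\Delta$-independent over $C_\Delta$. The remaining lower twists of $u'$ lie in $C_\Delta$, so $u'$ is triangular over $C_\Delta$.

Choose $\delta\in\Gamma$ with class $-t_0$, put $\eta:=\delta/3>\Delta$, and take an $\eta$-orthogonal basis $z$ of $S$. Let $S'$ be the $F$-span of $u$. In the matrix of $u$ with respect to $z$, choose an $m'\times m'$ minor of maximal size. By Cramer's rule, after reordering $z=(z',z'')$, the space $S'$ is the graph of a matrix whose entries have size at most $0$. It follows that
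\[
|a\,z''^f|\ge\max_j|f_j|-\eta\qquad\text{for all }a\in S'\text{ and }f\in F^{m-m'}.
\]
Let $y$ be the twist of $z''$ by $q_{-\eta}$. If $\max_j|f_j|=0$, then $|ay^f|\ge-2\eta$, and so $ay^f\notin D$. Therefore $y$ is $\Q$-linearly independent modulo the span of $\cB$, $S\cap D$ and the lower twists of $y$.

Given finitely many of those lower twists, choose a basis of their span modulo $\cB\cdot(S\cap D)$. Apply Lemma~\ref{l:cut} to this basis together with $y$. We find that $y$ is triangular over $D(\cB)$, a field which contains $E_{\le-\delta}$ and the lower twists of $u'$. Moreover, $C_\Delta$ contains $E_{\le-\delta}$, the tuple $y$ and its lower twists. So $(u',y)$ is triangular over $E_{\le-\delta}$. Its length is at least $m-c$, which proves $(*)$.
\end{proof}

\subsection{From Ax--Schanuel to unlikely intersections}\label{s:applications}

\subsubsection{Varieties with parameters}
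Let $\cV\subset\Gm^n\times\Gm^e$ be a closed subvariety over an algebraically closed field of characteristic $p$. For an irreducible $\cX\subset\cV$, let $\Lambda(\cX)\subset\Z^n$ be the group of characters \emph{of the first factor} that are constant on $\cX$. Set $\df(\cX):=n-\rk\Lambda(\cX)-\dim\cX$, and define optimality as in the introduction.

\begin{prop}\label{p:family}
Suppose that $\cV$ is defined by equations of degree at most $D$. There is $N=N(p,n,e,D)$ such that $\Lambda(\cX)$ is $N$-sparse for every optimal $\cX\subset\cV$.
\end{prop}

\begin{proof}
Otherwise there are such varieties $\cV_i$ over fields $k_i$, and optimal $\cX_i\subset\cV_i$, such that $\Lambda(\cX_i)$ is not $i$-sparse. Let $\cX\subset\cV$ be their ultraproducts, and let $(x,t)$ be the ultraproduct of generic points of the $\cX_i$. We use the notation of Section~\ref{ss:running} for $x$. Then $\df(\cX)=r-\dim\cX$.

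Let $m$ be the dimension of the $F_{\Gamma_\infty}$-span of $x$. Theorem~\ref{t:as} gives $\td_{\Gamma_\infty}(x/k)\ge m-r+d$. The tuple $t$ has $\dim\cX-d$ entries that are internally algebraically independent over $E$, and these are $\Gamma_\infty$-independent over $E$. Hence
\[
\td_{\Gamma_\infty}(x,t/k)\ge m-r+\dim\cX.
\]
Let $\cY\supset\cX$ be given by Lemma~\ref{l:dimension}. Since $D$ is fixed, $\cV$ is defined by finitely many Frobenius polynomials, so $\cY\subset\cV$.

The $F_{\Gamma_\infty}$-linear relations on $x$ form a space of dimension $n-m$. Clearing denominators, we find a basis $a_1,\ldots,a_{n-m}$ whose entries are finite sums of terms $\pm p^j$ with $j\in\Z^*$ and $j\ge0$. These vectors remain independent over $\Q^*$. Each $x^{a_j}$ lies in $k$, so the corresponding character is constant on $\cY$. Therefore
\[
\df(\cY)\le m-\dim\cY\le r-\dim\cX=\df(\cX).
\]
By optimality, $\cY=\cX$. Since $\dim\cY\ge m-r+\dim\cX$, this gives $m\le r$. So the $a_j$ span $\Lambda(\cX)\otimes\Q^*$, which has dimension $n-r$. Thus there is one $N$ such that $\Lambda(\cX_i)$ is $N$-sparse for almost all $i$, a contradiction.
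\end{proof}

\subsubsection{Proof of Theorem A}
\begin{proof}
For $K_0=K$, this is Proposition~\ref{p:family} with $e=0$.

In general, let $t\in(K^\times)^e$ list the nonzero coefficients of a system of equations for $V$, and let $B\subset\Gm^e$ be its locus over $K_0$. The same equations define a $K_0$-variety $\cV\subset\Gm^n\times B$ with fiber $\cV_t=V$. Let $\cY\subset\cV$ be an irreducible $K_0$-subvariety dominating $B$. Every component $Y$ of $\cY_t$ has dimension $\dim\cY-\dim B$, and the $K_0$-closure of $Y\times\{t\}$ is $\cY$. Hence
\[
\Lambda(Y)=\Lambda(\cY),\qquad\df(Y)=\df(\cY)+\dim B.
\]

Let $X\subset V$ be $K_0$-optimal, and let $\cX$ be the $K_0$-closure of $X\times\{t\}$. Then $\Lambda(\cX)=\Lambda(X)$ and $\df(\cX)+\dim B\le\df(X)$. Choose a maximal irreducible $\cY\supset\cX$ in $\cV$ with $\df(\cY)\le\df(\cX)$. It is optimal. A component $Y\supset X$ of $\cY_t$ satisfies $\df(Y)\le\df(X)$, so $Y=X$. Thus $\Lambda(X)=\Lambda(\cY)$, and Proposition~\ref{p:family} applies.
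\end{proof}

\subsubsection{Atypical components, lacunary polynomials and counting}

\begin{cor}\label{c:atypical}
Let $V$ and $N$ be as in Theorem~A. Let $T$ be a coset defined over $K_0$, and let $X\subset V\cap T$ be irreducible with $\dim X>\dim V+\dim T-n$. Then $\Lambda(X)$ contains a nonzero $N$-sparse vector.
\end{cor}

\begin{proof}
We have $\df(X)\le\dim T-\dim X<n-\dim V$. Choose a maximal irreducible $Y\supset X$ in $V$ with $\df(Y)\le\df(X)$. Then $Y$ is $K_0$-optimal and $\df(Y)<n-\dim Y$. So $\Lambda(Y)$ is nonzero and $N$-sparse. It is saturated and contained in $\Lambda(X)$.
\end{proof}

In characteristic zero, the next statement, with bounded vectors in place of sparse ones, was conjectured by Schinzel. It was proved by Bombieri and Zannier for algebraic coefficients; see the appendix to \cite{schinzel}.

\begin{cor}
Let $f,g\in K[x_1,\ldots,x_n]$ be coprime. There exists $N$ with the following property. If $a\in\Z^n$, if $\xi\in K^\times$ is not a root of unity, and if
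\[
f(\xi^{a_1},\ldots,\xi^{a_n})=g(\xi^{a_1},\ldots,\xi^{a_n})=0,
\]
then $a\cdot b=0$ for some nonzero $N$-sparse vector $b$.
\end{cor}

\begin{proof}
The variety $f=g=0$ has dimension at most $n-2$, and the given point lies on a subtorus of dimension at most $1$. Corollary~\ref{c:atypical}, with $K_0=\overline\F_p$, gives $\xi^{a\cdot b}\in\overline\F_p$ for a nonzero $N$-sparse $b$. Hence $a\cdot b=0$.
\end{proof}

\begin{cor}
In the setting of Theorem~A, there is $\kappa>0$ such that, for $H\ge3$, at most $O((\log H)^\kappa)$ of the groups $\Lambda(X)$ are spanned over $\Q$ by integer vectors with entries bounded by $H$.
\end{cor}

\begin{proof}
A saturated subgroup is determined by the ratios of its Pl\"ucker coordinates. Each ratio can be written as $a/b$, with integers bounded by $H':=n!H^n$. It can also be written as $\alpha/\beta$, with $N'$-sparse integers, where $N':=n!N^n$. Let $g$ be the least integer with $p^g>2N'H'$.

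Split the exponents occurring in $\alpha$ and $\beta$ into blocks, cutting wherever two consecutive ones differ by at least $g$. Let $j$ be the largest exponent of the lowest block. The contribution of this block to $b\alpha-a\beta=0$ is divisible by $p^{j+g}$ and smaller than $p^{j+g}$ in absolute value, so it vanishes. Repeating the argument, we see that every block contributes zero.

Some block has nonzero $\beta$-part. Dividing it by its lowest power of $p$, we express $a/b$ as a quotient of two $N'$-sparse integers with exponents less than $2N'g$. There are $O((\log H)^{2N'})$ such quotients.
\end{proof}

\begin{thebibliography}{99}

\bibitem{av} D.~Abramovich and J.~F.~Voloch, \emph{Toward a proof of the Mordell--Lang conjecture in characteristic $p$}, Internat. Math. Res. Notices (1992), no.~5, 103--115.

\bibitem{ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

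\bibitem{bhmw} A.~Baudisch, M.~Hils, A.~Martin-Pizarro and F.~O.~Wagner, \emph{Die b\"ose Farbe}, J. Inst. Math. Jussieu \textbf{8} (2009), 415--443.

\bibitem{bns} G.~Binyamini, D.~Novikov and F.~M.~Saettone, \emph{Ax--Schanuel for the Drinfeld $j$-function}, arXiv:2609.37595.

\bibitem{bcfn} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{bmz} E.~Bombieri, D.~Masser and U.~Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. (2007), rnm057.

\bibitem{dm} H.~Derksen and D.~Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. Lond. Math. Soc. \textbf{104} (2012), 1045--1083.

\bibitem{hp} P.~Habegger and J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 813--858.

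\bibitem{hrushovski} E.~Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem{kow19} P.~Kowalski, \emph{Ax--Schanuel condition in arbitrary characteristic}, J. Inst. Math. Jussieu \textbf{18} (2019), 1157--1213.

\bibitem{kow26} P.~Kowalski, \emph{From Ax--Schanuel to green fields in positive characteristic}, arXiv:2612.38613.

\bibitem{levin} A.~Levin, \emph{Difference algebra}, Springer, 2008.

\bibitem{masser} D.~Masser, \emph{Unlikely intersections for curves in multiplicative groups over positive characteristic}, Q. J. Math. \textbf{65} (2014), 505--515.

\bibitem{ms} R.~Moosa and T.~Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. \textbf{126} (2004), 473--522.

\bibitem{pink} R.~Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

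\bibitem{poizat} B.~Poizat, \emph{L'\'egalit\'e au cube}, J. Symbolic Logic \textbf{66} (2001), 1647--1676.

\bibitem{schinzel} A.~Schinzel, \emph{Polynomials with special regard to reducibility}, with an appendix by U.~Zannier, Cambridge University Press, 2000.

\bibitem{zilber} B.~Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. \textbf{65} (2002), 27--44.

\end{thebibliography}

\end{document}
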